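# Homological stability for curves on quiver moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare algebraic and continuous maps from a smooth projective curve to a projective moduli space of stable quiver representations. After discarding the curves that factor through finitely many thin morphisms, the algebraic mapping space is irreducible. It has the integral homology of the continuous mapping space in a range of degrees that tends to infinity as the curve class moves away from the boundary of the nef cone. This proves the homological Cohen–Jones–Segal conjecture for these varieties, in every genus.

## 1. Introduction

Segal [Se] proved that algebraic maps of large degree from a curve to projective space approximate continuous maps in homology. The Cohen–Jones–Segal conjecture [CJS] predicts similar behavior for much more general targets. Results of this kind are known for Grassmannians [Kw], flag varieties [BHMM], toric varieties [Gu] and certain varieties with a dense orbit of a solvable group [BHM]. More recently they were obtained for del Pezzo surfaces of degree five [DT] and four [DLTT]; see [Ta] for a survey, and [BS, BFG] for related results. As in Manin's conjecture, one expects that some accumulating curves must in general be discarded [LT].

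We treat moduli spaces of quiver representations. These include Kronecker moduli and quotients of configurations of points and subspaces, which usually have no dense orbit. Call a finite morphism $Y\to M$ from an integral variety **thin** if it is not birational. Let $\Sigma$ be a smooth projective complex curve of genus $g$. For a finite set $\mathcal Z$ of thin morphisms, let $\operatorname{Mor}^{\mathcal Z}_\beta(\Sigma,M)$ be the scheme of maps of class $\beta$ that factor through no member of $\mathcal Z$. Let $C\subset H_2(M,\mathbb R)$ be the dual of the effective cone.

**Theorem 1.1.** *Let $M$ be the moduli space of stable representations of an acyclic quiver with an indivisible dimension vector. Assume that semistability equals stability and that $\dim M>0$. There is a finite set $\mathcal Z_0$ of thin morphisms with the following property. Given $\Sigma$, a finite set $\mathcal Z\supset\mathcal Z_0$ of thin morphisms and $n\ge0$, for every integral class $\beta\in C$ far enough from $\partial C$:*

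1. *$\operatorname{Mor}^{\mathcal Z}_\beta(\Sigma,M)$ is an irreducible local complete intersection of dimension $-K_M\cdot\beta+(1-g)\dim M$.*
2. *Its inclusion in the space of continuous maps induces isomorphisms*
$$H_i(\operatorname{Mor}^{\mathcal Z}_\beta(\Sigma,M),\mathbb Z)\simeq H_i(\operatorname{Map}_\beta(\Sigma,M),\mathbb Z),\qquad i\le n.$$

*Statement 2 also holds for based maps. In particular, the $i$-th homology of the based algebraic mapping space is independent of $\beta$ far from $\partial C$.*

To our knowledge, the theorem is new already for general Kronecker moduli. It concerns homology only, and it does not give an explicit stable range. We also obtain:

- a triangulation of $C$ by flags of subrepresentations (Theorem 3.3);
- an example in which thin covers must be discarded (Example 7.3).

The starting point is an idea of Zveryk [Zv]. He computes the stable cohomology of quiver moduli from the ambient stack, by using the quantities $\langle v,d-v\rangle$ to show that Harder–Narasimhan strata have large codimension. We apply this to quiver bundles on $\Sigma$. Here a stratum has codimension at least $\sum t_k\langle c^k,d-c^k\rangle-O(1)$, where the $t_k$ are gaps between slopes and the $c^k$ are ranks. Some of these terms vanish, and they determine where the general curve lies.

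In Section 2, we fix notation. In Section 3, we study the vanishing terms, and attach to each cone of the triangulation a linear presentation of the representation stack outside codimension two.

In Section 4, we prove the codimension estimates. In Section 5, we recover the missing subset of codimension two by an induction that runs Vassiliev's resolution backwards.

In Section 6, we prove the theorem under a condition (∗). In Section 7, we remove this condition and give examples.

## 2. Quiver Moduli and Spaces of Curves

### 2.1. Moduli of representations

Let $Q$ be an acyclic quiver and $d$ an indivisible dimension vector with all $d_i>0$. Put $|d|=\sum d_i$ and
$$\langle a,b\rangle=\sum_i a_ib_i-\sum_{i\to j}a_ib_j,\qquad V=\bigoplus_{i\to j}\operatorname{Hom}(\mathbb C^{d_i},\mathbb C^{d_j}),\qquad G=\prod_i\mathrm{GL}_{d_i}.$$
A weight $\sigma\in\mathbb Z^{Q_0}$ defines a character $\chi_\sigma=\prod\det_i^{\sigma_i}$ and a linear form on dimension vectors. A polynomial $\phi$ is a semi-invariant of weight $\sigma$ if $\phi(\gamma x)=\chi_\sigma(\gamma)\phi(x)$. Since $Q$ is acyclic, invariant polynomials are constant.

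Fix a weight $\theta$ with $\theta(d)=0$. A representation is stable if $\theta$ is positive on its proper nonzero subrepresentations. Let $V^s$ be the stable locus. Under the hypotheses of Theorem 1.1, $M=V^s/G$ is smooth and projective and $[V^s/G]\simeq M\times B\mathbb C^*$ [Ki]. Until Section 7 we assume
$$\operatorname{codim}(V\setminus V^s)\ge2.\tag{$*$}$$

Then $V^s$ is 2-connected, so $M$ is simply connected and $H_2(M,\mathbb Z)=\mathbb Z^{Q_0}/\mathbb Zd$. We represent curve classes by vectors $\beta\in\mathbb Z^{Q_0}$. Line bundles on $M$ correspond to weights vanishing on $d$, and their sections to semi-invariants. The anticanonical degree is
$$\kappa(\beta)=\langle\beta,d\rangle-\langle d,\beta\rangle.$$

Call $e$ **generic** if a general point of $V$ has a subrepresentation of dimension $e$. By King's criterion [Ki], $C$ is generated by the generic vectors. It has nonempty interior because $M$ is projective.

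### 2.2. Quiver bundles

A **quiver bundle** of degree $\beta$ is a pair $(\mathcal E,s)$. Here $\mathcal E=(\mathcal E_i)$ consists of vector bundles on $\Sigma$ of ranks $d_i$ and degrees $\beta_i$, and $s$ is a section of $\mathcal V=\bigoplus_{i\to j}\mathcal Hom(\mathcal E_i,\mathcal E_j)$. Those with $s(\Sigma)\subset V^s$ form the stack $\operatorname{Mor}_\beta(\Sigma,M)\times\mathcal Pic$, where $\mathcal Pic$ is a component of the Picard stack.

The *slopes* of a vector bundle are its Harder–Narasimhan (HN) slopes, with multiplicity.

**Theorem 2.1** ([AB]).

1. *Let $H$ be a connected linear algebraic group and $I\subset\Sigma$ a finite set. The stack $\operatorname{Bun}_{H,I}$ of $H$-bundles framed along $I$ has the homotopy type of $\operatorname{Map}((\Sigma,I),BH)$.*
2. *Vector bundles with slopes $u_1\ge\dots\ge u_r$ form a stack of dimension $r^2(g-1)-\sum_{p<q}(u_p-u_q)+O(1)$, where the constant depends only on $r$ and $g$.*

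The proof of 1, by Dolbeault operators modulo gauge, does not use reductivity.

### 2.3. Topological conventions

A map $A\to B$ is **$n$-acyclic** if $H_i(B,A;\mathbb Z)=0$ for $i\le n$. Every map is $(-1)$-acyclic. Homotopy types of algebraic stacks are those of their analytifications.

**Theorem 2.2** ([HL]). *If $X$ is a local complete intersection of pure dimension and $Y\subset X$ is a closed subvariety of codimension at least $c$, then $X\setminus Y\to X$ is $(c-1)$-acyclic.*

## 3. Canonical Flags

Let $\mathbf e=(0=e^0<e^1<\dots<e^l=d)$ be a chain of dimension vectors, and put $f^k=e^k-e^{k-1}$. Let $P\subset G$ be the stabilizer of the standard flag of this type, with Levi subgroup $L$. The representations preserving the flag form a subspace $V_P=V_0\oplus V_+$, where $V_0$ is the block diagonal part. The fibres of the projective morphism
$$\pi_{\mathbf e}:G\times^PV_P\to V$$
parametrize flags of subrepresentations. The dimension of its source is $\dim V+\sum_{j<k}\langle f^j,f^k\rangle$ [Sc2]. For the chain $0<e<d$ we write $\pi_e$.

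A chain is **generic** if $\pi_{\mathbf e}$ is surjective. A vector $e$ is **canonical** if $\pi_e$ is birational, so that a general $X\in V$ has a unique subrepresentation $X_e$ of dimension $e$. A generic chain of canonical vectors is a **canonical chain**. These notions are close to the strongly perpendicular vectors of [DW] and the well-covering pairs of [Re]; see also [Fe].

**Lemma 3.1.** *Let $\mathbf e$ be canonical. Then $\pi_{\mathbf e}$ is birational, and its Jacobian $J$ on $V_P$ depends only on the $V_0$-component. The map $\pi_{\mathbf e}$ is an isomorphism over an open set $V'$ whose complement has codimension at least two and whose preimage is $\{J\ne0\}$.*

*Proof.* For $\mathbf e$ and each of its subchains the general fibre is one point, so the map is birational. For a subchain with successive differences $a,b,c$, this gives
$$\langle a,b+c\rangle=\langle a+b,c\rangle=\langle a,b\rangle+\langle a,c\rangle+\langle b,c\rangle=0.$$
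Hence $\langle a,c\rangle=0$. Thus $\langle e^j,d-e^k\rangle=0$ for $j\le k$, and so $\langle f^j,f^k\rangle=0$ for $j<k$.

The Jacobian at $x$ is the determinant of $\mathfrak g/\mathfrak p\to V/V_P$, $a\mapsto a\cdot x$. This map is block triangular. Its diagonal blocks are square by the above, and they involve only the $V_0$-component. The last assertion is Zariski's main theorem. ∎

For a canonical $e$, write the rational map $X\mapsto\bigwedge^{|e|}X_e$ as a polynomial map $\Psi_e:V\to\bigwedge^{|e|}\mathbb C^{|d|}$ with coprime components. It is nonzero wherever the rational map is regular. It is unique up to a scalar, so there is a weight $\sigma_e$ with
$$\Psi_e(\gamma x)=\chi_{\sigma_e}(\gamma)^{-1}\gamma\Psi_e(x).$$

**Lemma 3.2.** *Let $X$ be general and $X'\subset X$ a subrepresentation. Then $\sigma_e(\underline{\dim}\,X')\le\dim(X'\cap X_e)$. If $e$ and $e'$ lie in a canonical chain, then $\sigma_e(e')=\min(|e|,|e'|)$.*

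*Proof.* Let $\lambda(t)\in G$ act by $t$ on $X'$ and by $1$ on a complement. Then $\lambda(t)X$ has a limit as $t\to0$. Therefore
$$\Psi_e(\lambda(t)X)=t^{-\sigma_e(\underline{\dim}X')}\lambda(t)\Psi_e(X)$$
has a limit. The lowest power of $t$ in $\lambda(t)\Psi_e(X)$ is $\dim(X'\cap X_e)$, which proves the inequality.

In the second case take $X'=X_{e'}$ and a complement compatible with the flag. The limit of $\lambda(t)X$ has the same $V_0$-component as $X$, so it lies in $V'$. There $\Psi_e\neq0$, and equality follows. ∎

**Theorem 3.3.** *Every $\beta\in\mathbb R^{Q_0}$ whose class lies in $C$ can be written uniquely as*
$$\beta=\sum_k\mu_kf^k,\qquad\mu_1>\dots>\mu_l,$$
*for a canonical chain $\mathbf e$.*

*Proof.* Equivalently, $\beta\equiv\sum_{0<k<l}t_ke^k$ modulo $\mathbb Rd$, with $t_k=\mu_k-\mu_{k+1}>0$.

For existence, put $q(e)=|e|(|d|-|e|)$. Minimize $\sum t_eq(e)$ over all expressions $\beta\equiv\sum t_ee$ with $t_e\ge0$ and $e\ne0,d$ generic. By linear programming duality, there is a linear form $\lambda$ with $\lambda(d)=0$ and $\lambda(e)\le q(e)$ for all generic $e$, with equality when $t_e>0$.

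Suppose two incomparable subrepresentations $X',X''$ of a general $X$ both give equality. Strict concavity of $q$ yields
$$\lambda(X'+X'')+\lambda(X'\cap X'')=q(X')+q(X'')>q(X'+X'')+q(X'\cap X''),$$
a contradiction. So the subrepresentations giving equality form a flag. In particular, each is the only one of its dimension vector, and the resulting chain is canonical.

For uniqueness, let $w_a$ be the orthogonal projection of $(1^a,0^{|d|-a})$ to the hyperplane of coordinate sum zero. The vectors $w_1,\dots,w_{|d|-1}$ are linearly independent, and $(w_a,w_b)=\min(a,b)-ab/|d|$. Suppose $\sum t_je^j\equiv\sum t'_ke'^k$. Put
$$w=\sum t_jw_{|e^j|},\qquad w'=\sum t'_kw_{|e'^k|},\qquad\vartheta=\sum_jt_j\Big(\sigma_{e^j}-\frac{|e^j|}{|d|}\,|\cdot|\Big).$$
The form $\vartheta$ vanishes on $d$. Evaluating it on both expressions with Lemma 3.2 gives $(w,w)\le(w,w')$. By symmetry $(w',w')\le(w,w')$, so $w=w'$. Thus $t=t'$ and $|e^j|=|e'^j|$, and every inequality used is an equality. This gives $\dim(X_{e^j}\cap X_{e'^j})=|e^j|$, so the chains agree. ∎

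Hence the cones $C_{\mathbf e}$ spanned by canonical chains form a simplicial fan with support $C$.

**Proposition 3.4.** *Let $\mathbf e$ be a canonical chain such that $C_{\mathbf e}$ meets the interior of $C$.*

1. *$L$ has an open orbit $Lx_0$ in $V_0$.*
2. *Put $W=x_0+V_+$, and let $P_0\subset P$ be its stabilizer. Then $G\times^{P_0}W$ maps isomorphically onto an open set $V^\circ\subset V$ whose complement has codimension at least two.*
3. *The map $\pi_1(P_0)\to\pi_1(G)=\mathbb Z^{Q_0}$ is an isomorphism.*

*Proof.* Suppose that an $L$-stable irreducible hypersurface $\{\phi=0\}\subset V_0$ meets $\{J\ne0\}$. It defines a $G$-stable hypersurface of $V'$. Its closure in $V$ is cut out by a semi-invariant $\phi_1$ of some weight $\sigma\ne0$.

The restriction of $\phi_1$ to $V_P$ is a product of $\phi$ and factors of $J$, so it depends only on the $V_0$-component. Scalars on the graded pieces act trivially on $V_0$. Hence $\sigma(f^k)=0$ for all $k$. Thus $\sigma$ is nonnegative on $C$ and vanishes at an interior point, a contradiction.

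So there are only finitely many $L$-stable hypersurfaces, and invariant rational functions on $V_0$ are constant. Rosenlicht's theorem gives 1. The open orbit lies in $\{J\ne0\}$, with complement of codimension at least two there. Lemma 3.1 now gives 2. Finally, $G/P_0$ is homotopy equivalent to $V^\circ$, which is 2-connected. This gives 3. ∎

The group $P_0$ is the unit group of an algebra $\mathfrak p_0$: the endomorphisms that preserve the flag and whose graded part commutes with $x_0$. Let $X_a$ run over the indecomposable summands of the graded pieces of $x_0$, where $X_a$ occurs $m_a$ times in the piece $k(a)$. The reductive quotient of $P_0$ is $\prod_a\mathrm{GL}_{m_a}$. Statement 3 says that the vectors $\underline{\dim}\,X_a$ form a basis of $\mathbb Z^{Q_0}$. We have
$$f^k=\sum_{k(a)=k}m_a\,\underline{\dim}\,X_a.\tag{3.1}$$

**Definition 3.5.** The set $\mathcal Z_0$ consists of:

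- the irreducible components of the loci in $M$ of representations that have a flag of non-generic type, or that lie outside one of the sets $V^\circ$;
- for each $e$ such that $\pi_e$ is generically finite of degree at least two, the Stein factorization of the relative quiver Grassmannian $\pi_e^{-1}(V^s)/G\to M$.

For a finite morphism $Y\to M$, the map $\operatorname{Mor}(\Sigma,Y)\to\operatorname{Mor}(\Sigma,M)$ is proper. So $\operatorname{Mor}^{\mathcal Z}_\beta$ is open in $\operatorname{Mor}_\beta$.

## 4. Codimension Estimates

For $\beta$ as in Theorem 3.3, let $\Pi^\beta_i$ be the concave polygon starting at the origin with slope $\mu_k$ on a segment of length $f^k_i$. It ends at $(d_i,\beta_i)$. It is a continuous piecewise linear function of $\beta$, hence Lipschitz.

Let $\mathcal U_R$ be the stack of tuples $\mathcal E$ of degree $\beta$ such that every rank $r$ subbundle of $\mathcal E_i$ has degree at most $\Pi^\beta_i(r)+R$. It is open and of finite type. By Theorem 2.1, the codimension of its complement tends to infinity with $R$, uniformly in $\beta$.

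**Lemma 4.1.** *There is $a>0$ such that, for all $\beta\in C$ and $R\geq0$, the maps in $\operatorname{Mor}^{\mathcal Z_0}_\beta$ with $\mathcal E\notin\mathcal U_R$ form a set of dimension at most $\kappa(\beta)-aR+O(1)$.*

*Proof.* Fix the slopes $u_{i,p}$ of the bundles $\mathcal E_i$. Let $v_1>\dots>v_r$ be their distinct values, and put $t_k=v_k-v_{k+1}$. Let $c^k$ be the rank vector of the HN subbundles with slopes at least $v_k$. These subbundles are preserved by $s$, and $\beta=\sum_{k<r}t_kc^k+v_rd$.

We have $h^0(\mathcal V)\le\sum_{i\to j}\sum_{p,q}(u_{j,q}-u_{i,p})_++O(1)$. The same sum without positive parts equals $\kappa(\beta)$. By Theorem 2.1, the stratum has dimension at most
$$\kappa(\beta)+\sum_{i\to j}\sum_{p,q}(u_{i,p}-u_{j,q})_+-\sum_i\sum_{p,q}(u_{i,p}-u_{i,q})_++O(1)=\kappa(\beta)-\sum_kt_k\langle c^k,d-c^k\rangle+O(1).$$

By Definition 3.5, the chain $(c^k)$ is generic, and each member either is canonical or satisfies $\langle c^k,d-c^k\rangle\ge1$. Let $\tau$ be the sum of the $t_k$ over the non-canonical members. The dimension is then at most $\kappa(\beta)-\tau+O(1)$.

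Deleting these terms from the expression for $\beta$ gives a vector $\beta'=\beta+O(\tau)$, written as in Theorem 3.3. The HN polygon of $\mathcal E_i$ is $\Pi_i^{\beta'}+O(\tau)=\Pi_i^\beta+O(\tau)$. So $\mathcal E\notin\mathcal U_R$ forces $\tau\ge aR$. ∎

It suffices to prove Theorem 1.1 along a subsequence of any sequence of classes whose distance from $\partial C$ tends to infinity. Pass to a subsequence in which the chain of Theorem 3.3 is constant and each gap is bounded or tends to infinity. Delete the members with bounded gap. We obtain a fixed canonical chain $\mathbf e$ with
$$\beta=\sum_k\mu_kf^k+O(1),\qquad\mu_k-\mu_{k+1}\to\infty.\tag{4.1}$$
Its cone meets the interior of $C$, so Proposition 3.4 applies. We fix this sequence through Section 6.

A statement holds **eventually** if, for every sufficiently large $R$, it holds for all but finitely many $\beta$ in the sequence.

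Let $\mathcal A$ be the stack of quiver bundles with $\mathcal E\in\mathcal U_R$ and with $s$ generically in $V^\circ$. Each such quiver bundle has a unique flag of $s$-stable subbundles of type $\mathbf e$. Any flag of subbundles of this type defines a subbundle $\mathcal V_+\subset\mathcal V$.

**Lemma 4.2.** *Fix $b$ and $\ell$. Eventually the following hold for all effective divisors $D$ of degree at most $\ell$.*

1. *Suppose $\mathcal E\in\mathcal U_R$ has a flag $(\mathcal W_k)$ of type $\mathbf e$ with total degrees $\deg\mathcal W_k\ge\sum_{j\le k}\mu_j|f^j|-b$. Then $H^1(\mathcal V_+(-D))=0$.*
2. *For $(\mathcal E,s)\in\mathcal A$, we have $H^1(\mathcal V_+(-D))=0$.*
3. *$\mathcal A$ is smooth of the expected dimension. After adding a trivialization of $\mathcal E|_D$, the map $s\mapsto s|_D\in V(\mathcal O_D)$ is smooth.*

*Proof.* In 1, the assumed lower bound and the upper bounds defining $\mathcal U_R$ determine the degree of $\mathcal W_k$ at each vertex up to $O(R+b+1)$. Apply the upper bounds to preimages of subbundles of $\mathcal W_k/\mathcal W_{k-1}$. This shows that all slopes of this quotient are $\mu_k+O(R+b+1)$. By (4.1), the slopes of $\mathcal V_+$ tend to infinity.

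In 2, $\Psi_{e^k}(s)$ is a nonzero map from a line bundle of degree $\sigma_{e^k}(\beta)$ to $\det\mathcal W_k$. By Lemma 3.2, $\sigma_{e^k}(\beta)=\sum_{j\le k}\mu_j|f^j|+O(1)$. So 1 applies.

In 3, the obstructions lie in $H^1(\mathcal N(-D))$, where $\mathcal N$ is the cokernel of $\bigoplus\mathcal End(\mathcal E_i)\to\mathcal V$. By Proposition 3.4, the map $\mathcal V_+\to\mathcal N$ is generically surjective. So this group vanishes by 2. ∎

Let $\mathcal G\subset\operatorname{Mor}_\beta(\Sigma,M)$ be the open subscheme of maps whose quiver bundle lies in $\mathcal A$. The next proof uses the moment method of Poonen and Slavov [PS].

**Lemma 4.3.** *Fix $k$ and a thin morphism $Y\to M$. Eventually, the maps factoring through $Y$ have codimension at least $k$ in $\mathcal G$.*

*Proof.* Stratify $\mathcal A$ by the degrees of the flag. Each stratum is fibred in affine spaces $\Gamma$ under $H^0(\mathcal V_+)$, obtained by fixing the flagged bundle and the graded part of $s$. It suffices to bound the codimension in each $\Gamma$.

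On a dense open set $\Sigma'\subset\Sigma$, the values of $s\in\Gamma$ lie in a copy of $W$. By Lemma 4.2, evaluation at any $2k$ points of $\Sigma'$ is a surjective affine map $\Gamma\to W^{2k}$. This settles the case where $Y\to M$ is not surjective.

Otherwise, $W^s=W\cap V^s\to M$ is smooth with irreducible fibres. So $W^s\times_MY\to W^s$ is an irreducible cover of degree at least two. Spread out all the data and specialize to large finite fields $\mathbb F_q$ over which the Galois closure is geometrically connected. By Jordan's theorem and Chebotarev's theorem, a proportion at least $\eta>0$ of the points of $W(\mathbb F_q)$ lie in $W^s$ and have no rational preimage. Here $\eta$ is independent of $q$.

For $p\in\Sigma'(\mathbb F_q)$, let $\varepsilon_p$ be the indicator that $s(p)$ is such a point. These random variables on $\Gamma(\mathbb F_q)$ are $2k$-wise independent. So the $2k$-th central moment of $\sum_p\varepsilon_p$ is $O(q^k)$, while its mean is $\gg q$. The probability that the sum vanishes is therefore $O(q^{-k})$.

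The sum vanishes whenever the map lifts to $Y$. Pairs consisting of $s$ and a lift form a scheme of finite type, quasi-finite over $\Gamma$. By the Lang–Weil estimates, its dimension is at most $\dim\Gamma-k$. ∎

## 5. Quiver Bundles with Prescribed Jets

We first replace stacks by varieties, as in [Kw]. For large $m_0$ and $r$, let $U$ parametrize $\mathcal E\in\mathcal U_R$ together with surjections $\mathcal O(-m_0)^r\to\mathcal E_i$. This is a smooth quasi-projective variety. It is open in a vector bundle over $\mathcal U_R$, with complement of arbitrarily large codimension in each fibre.

"Highly connected" will mean that the connectivity eventually exceeds any number fixed in advance. By Theorem 2.1, $U\to\operatorname{Map}_\beta(\Sigma,BG)$ is highly connected.

Let $D$ be an effective divisor with support $|D|$. Let $U_D$ parametrize points of $U$ with a trivialization of $\mathcal E|_D$. For an affine subspace $\xi\subset V(\mathcal O_D)$, let $A_\xi$ parametrize points of $U_D$ with a section $s$ such that $(\mathcal E,s)\in\mathcal A$ and $s|_D\in\xi$. It is eventually smooth, by Lemma 4.2.

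Raising the multiplicities of $D$, and replacing $\xi$ by its preimage, changes $U_D$ and $A_\xi$ by torsors under a unipotent group. This does not affect their homotopy types.

**Theorem 5.1.** *Fix $n$ and $\ell$. Eventually, $A_\xi\to U_D$ is $n$-acyclic for all $D$ of degree at most $\ell$ and all $\xi$.*

This is not a statement about fibres, since the image of $\mathcal A$ in $\mathcal U_R$ can have very large codimension. We prove it by induction on $n$.

### 5.1. Removing a subset of codimension two

For a semialgebraic map $f:A\to B$ of manifolds, put $\mathcal K=\operatorname{Cone}(Rf_!\omega_A\to\omega_B)$, where $\omega$ is the dualizing complex. For $B'\subset B$ open, $H_c^{-i}(B',\mathcal K)=H_i(B',f^{-1}B')$.

**Lemma 5.2.** *Let $B\to S$ be a semialgebraic submersion whose composite with $f$ is also a submersion. Let $S'\subset S$ be a locally closed semialgebraic set of real codimension at least $c$. If $A_t\to B_t$ is $n$-acyclic for all $t\in S'$, then $H^{-i}_c(B|_{S'},\mathcal K)=0$ for $i\le n+c$.*

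*Proof.* By base change, the stalk at $t$ of the direct image of $\mathcal K$ with compact supports has cohomology $H_{j-\dim S}(B_t,A_t)$ in degree $-j$. Apply the Leray spectral sequence on $S'$, whose cohomological dimension is at most $\dim S-c$. ∎

Let $T_\xi$ be the space of points of $U_D$ with a smooth section $s$ of $\mathcal V$ such that, for some $x\in\xi$,
$$s=x+O(|z|^{\operatorname{mult}_pD})\qquad\text{at each }p\in|D|.$$
Here $z$ is a local coordinate at $p$. We use the $C^\infty$ topology.

Let $Z\subset V$ be a closed $G$-stable subvariety of codimension at least two. Call $\xi$ **separated from $Z$** if, for each $p\in|D|$, some polynomial vanishing on $Z$ has the same order $c<\operatorname{mult}_pD$ at $p$ on all $x\in\xi$. Sections in $T_\xi$ then avoid $Z$ on a punctured neighborhood of $|D|$, locally uniformly. So the sections avoiding $Z$ on $\Sigma\setminus|D|$ form open subsets $T_\xi(Z)$ and $A_\xi(Z)$.

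The next argument adapts Vassiliev's resolution [Va] and the approximation method of Mostovoy [Mo] and Aumonier [Au].

**Proposition 5.3.** *Assume Theorem 5.1 for $n-1$ and all $\ell$. Fix $\ell$ and $Z$. Eventually, for $\deg D\le\ell$ and $\xi$ separated from $Z$,*
$$H_i(T_\xi(Z),A_\xi(Z))\simeq H_i(U_D,A_\xi),\qquad i\le n.$$

*Proof.* **A finite-dimensional model.** The Fubini–Study metric on a very ample bundle $\mathcal O(1)$ turns
$$H^0(\mathcal V(m))\otimes\overline{H^0(\mathcal O(m))}$$
into a space of smooth sections of $\mathcal V$. These spaces increase with $m$ and contain the holomorphic sections. By Weierstrass approximation, their union is $C^\infty$-dense, uniformly over compact subsets of $U$. For large $m$ they form a vector bundle on $U$, and they interpolate arbitrary smooth jets of bounded order at a bounded number of points.

Let $B\subset T_\xi$ be the part lying in the $m$-th space. It is a semialgebraic manifold containing $A_\xi$, and it is an affine bundle over $U_D$. Approximating compact families and correcting their jets gives $H_*(T_\xi(Z))=\varinjlim_mH_*(B(Z))$.

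Put $\Delta=B\setminus B(Z)$, and let $\mathcal K$ be the complex attached to $A_\xi\to B$. By the long exact sequence, it suffices to prove
$$H_c^{-i}(\Delta,\mathcal K)=0,\qquad i\le n+1.\tag{5.1}$$

**The resolution.** For $b\in B$, let $F_b\subset\Sigma\setminus|D|$ be the set of points where the section meets $Z$. These sets form a closed subset of $B\times\Sigma$. Put $K=n+2$. Embed $\Sigma$ semialgebraically in a Euclidean space so that any $2K$ points are affinely independent.

Let $\mathcal X_k$ consist of the pairs $(b,y)$ with $y$ in the convex hull of at most $k$ points of $F_b$. The map $\rho:\mathcal X_K\to\Delta$ is proper. The set $\mathcal X_k\setminus\mathcal X_{k-1}$ is a bundle of open $(k-1)$-simplices over the space of pairs consisting of $b$ and a $k$-element subset of $F_b$.

Add to $B$ and $A_\xi$ an ordered configuration of $k\le2K$ points in $\Sigma\setminus|D|$, with frames of $\mathcal E$ at these points. By interpolation and Lemma 4.2, both resulting spaces submerse onto
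$$S=\operatorname{Conf}_k(\Sigma\setminus|D|)\times V^k.$$
Their fibres are spaces of the same kind as $B$ and $A_\xi$, for a divisor of degree at most $\ell+k$. By hypothesis the maps on fibres are $(n-1)$-acyclic. Lemma 5.2, applied to $S'=\operatorname{Conf}_k\times Z^k$, gives vanishing for $i\le n-1+4k$.

Forgetting the frames and the ordering preserves this bound, by the spectral sequence of a principal bundle. This remains true after a twist by the sign character. The dualizing complex of $\operatorname{Conf}_k$ lowers the bound by $2k$, and the open simplex lowers it by $k-1$. Hence
$$H_c^{-i}(\mathcal X_k\setminus\mathcal X_{k-1},\rho^*\mathcal K)=0,\qquad i\le n+k.$$
Therefore $H_c^{-i}(\mathcal X_K,\rho^*\mathcal K)=0$ for $i\le n+1$.

**The truncation error.** Let $\mathcal R$ be the cone of $\mathbb Z_\Delta\to R\rho_*\mathbb Z$. By the submersions above, the locus $\#F_b\ge j$ has real codimension at least $2j$ in both $B$ and $A_\xi$, for $j\le2K$. There are three cases.

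- If $\#F_b\le K$, the stalk $\mathcal R_b$ vanishes.
- If $F_b$ is finite with more than $K$ points, the stalk lies in degrees at most $K-1$. This locus has codimension at least $2K+2$.
- If $F_b$ is infinite, the stalk lies in degrees at most $3K-1$. This locus has codimension at least $4K$.

Estimating on $B$ and $A_\xi$ separately gives $H_c^{-i}(\Delta,\mathcal K\otimes^L\mathcal R)=0$ for $i\le K=n+2$. This proves (5.1). ∎

### 5.2. Curves in the linear locus

In this subsection, $Z=V\setminus V^\circ$. Since $P_0$ is the unit group of an algebra, $G\to G/P_0$ has a rational section. So there are a nonzero polynomial $h$ vanishing on $Z$ and a morphism $\gamma:\{h\ne0\}\to G$ with $x\in\gamma(x)W$.

Put $\mathcal O=\mathbb C[[z]]$ and $G_N=1+z^N\mathfrak g(\mathcal O)$. For an arc $x\in V(\mathcal O)$ with $h(x)\ne0$, define
$$\Lambda_x=\gamma(x)V_+((z))\cap V(\mathcal O),\qquad\Theta_x=\Lambda_x+\mathfrak g(\mathcal O)\cdot x,$$
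$$H_x=G_N\cap\gamma(x)P_0((z))\gamma(x)^{-1}.$$

**Lemma 5.4.** *Fix $c$. For sufficiently large $N$ and all arcs with $\operatorname{ord}h(x)\le c$:*

1. *$z^{N-1}V(\mathcal O)\subset\Theta_x$, and $\Theta_{x'}=\Theta_x$ whenever $x'\equiv x\pmod{z^N}$.*
2. *The natural map $[(x+z^N\Lambda_x)/H_x]\to[(x+z^N\Theta_x)/G_N]$ is an equivalence of stacks.*

*Proof.* The matrices $\gamma(x)^{\pm1}$ have poles of order $O(c)$. On the affine variety $\{h\ne0\}$, the surjection $\mathfrak g\oplus V_+\to V$, $(a,v)\mapsto a\cdot x+\gamma(x)v$, has a regular right inverse. Clearing denominators gives $z^{O(c)}V(\mathcal O)\subset\Theta_x$.

If $x'\equiv x\pmod{z^N}$, then $\gamma(x')\gamma(x)^{-1}\in G_{N-O(c)}$. So $\Theta_x$ and $\Theta_{x'}$ agree modulo $z^{N-O(c)}$. Both contain $z^{O(c)}V(\mathcal O)$, hence they are equal.

For $a\in\mathfrak g(\mathcal O)$ and $v\in\Lambda_x$,
$$(1+z^Na)(x+z^Nv)=x+z^N(a\cdot x+v)+O(z^{2N}).$$
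By 1, the error lies in $z^{N+1}\Theta_x$. Successive approximation gives $G_N(x+z^N\Lambda_x)=x+z^N\Theta_x$. An element of $G_N$ carrying one point of $x+z^N\Lambda_x$ to another lies in $H_x$, because $V^\circ=G\times^{P_0}W$. Both arguments work over any $\mathbb C$-algebra. ∎

**Proposition 5.5.** *Fix $c$ and $\ell$, and take $N$ sufficiently large. Let $I\subset\Sigma$ have at most $\ell$ points, and let $x_p$, $p\in I$, be polynomial arcs with $\operatorname{ord}h(x_p)\le c$. Put*
$$D=2N\sum_{p\in I}p,\qquad\xi=\prod_{p\in I}(x_p+z^N\Theta_{x_p})\bmod z^{2N}.$$
*Then $A_\xi(Z)\to T_\xi(Z)$ is highly connected, uniformly in $I$ and the $x_p$.*

*Proof.* Write $\gamma_p=\gamma(x_p)$. Constants below may depend on $c,N,\ell$, but not on $R$ or $\beta$.

**The algebraic side.** The group $\gamma_p^{-1}H_{x_p}\gamma_p$ has the form $1+z^N\mathfrak o$ for an order $\mathfrak o\subset\mathfrak p_0((z))$. Let $\mathcal H$ be the smooth group scheme on $\Sigma$ that equals $P_0$ outside $I$ and has these groups of $\mathcal O$-points along $I$. It acts on the affine bundle that equals $W$ outside $I$ and $\gamma_p^{-1}(x_p+z^N\Lambda_{x_p})$ at $p$.

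Glue Proposition 3.4(2) with Lemma 5.4(2). Forgetting the chart $U$ and the trivialization beyond order $N$, a point of $A_\xi(Z)$ becomes an $\mathcal H$-torsor with a section of the associated affine bundle. The tuple $\mathcal E$ depends only on the torsor. Let $\mathcal B\subset\operatorname{Bun}_{\mathcal H}$ be the open substack on which $\mathcal E\in\mathcal U_R$.

For large $N$, the group $\mathcal H(\mathcal O_p)$ has finite codimension in the kernel of $P_0(\mathcal O)\to P_0$. So $\operatorname{Bun}_{\mathcal H}\to\operatorname{Bun}_{P_0,I}$ is a fibration in affine spaces. The tuple $\mathcal E$ differs from the one induced by the $P_0$-bundle by modifications of bounded size along $I$.

By Proposition 3.4(3), the degree $\beta$ selects one component of $\operatorname{Bun}_{P_0,I}$. Let $\mathcal F_a$ be the vector bundles associated with the factors $\mathrm{GL}_{m_a}$. By (3.1) and (4.1),
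$$\deg\mathcal F_a=m_a\mu_{k(a)}+O(1).$$
Up to the bounded modifications, the $k$-th graded piece of the flag on $\mathcal E$ is an iterated extension of the $\mathcal F_a$ with $k(a)=k$. This has two consequences.

First, Lemma 4.2(1) applies on $\mathcal B$. The affine bundle is a torsor under $\mathcal V_+(-N\sum p)$, whose $H^1$ therefore vanishes. So its sections form an affine bundle over $\mathcal B$, and $A_\xi(Z)\to\mathcal B$ is highly connected.

Second, $\mathcal B$ contains all torsors for which the slopes of each $\mathcal F_a$ lie within $\epsilon R$ of $\mu_{k(a)}$, for a fixed $\epsilon>0$ and large $R$. The map $\operatorname{Bun}_{\mathcal H}\to\prod_a\operatorname{Bun}_{\mathrm{GL}_{m_a}}$ is smooth. By Theorem 2.1(2), the complement of $\mathcal B$ in its component has codimension tending to infinity with $R$.

Together with Theorem 2.1(1), this shows that
$$A_\xi(Z)\to\operatorname{Map}((\Sigma,I),BP_0)\tag{5.2}$$
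is highly connected onto the selected component.

**The topological side.** For a point of $T_\xi(Z)$, the frames in which $s$ lies in $W$ form a topological $P_0$-bundle on $\Sigma\setminus I$. Near $p$, choose a frame of $\mathcal E$ extending the given trivialization. Then $\gamma(s)$ trivializes this $P_0$-bundle on a punctured disc. Another choice changes the trivialization by $1+O(|z|^{N-O(c)})$. We obtain a $P_0$-bundle on $\Sigma$ framed along $I$, and hence a map
$$T_\xi(Z)\to\operatorname{Map}((\Sigma,I),BP_0).\tag{5.3}$$
It extends (5.2), since $\gamma_p^{-1}\gamma(s)=1+O(|z|^{N-O(c)})$.

The segment from $s$ to $x_p$ avoids $\{h=0\}$ on a small punctured disc, uniformly in compact families. So, up to weak equivalence, we may require $s=x_p$ near each $p$. We may also replace $U_D$ by $\operatorname{Map}_\beta((\Sigma,I),BG)$, up to a highly connected map.

The resulting space consists of maps from the complement of small discs to $[V^\circ/G]=[W/P_0]\simeq BP_0$, with prescribed boundary values and prescribed degree. The $\gamma_p$ trivialize the boundary values. Thus (5.3) is highly connected onto the same component, and the proposition follows. ∎

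### 5.3. Proof of Theorem 5.1

The case $n=-1$ is vacuous. Assume the theorem for $n-1$. By Lemma 5.2, applied to $A_\xi\to U_D\times\xi$ over $\xi$, we may assume that $\xi$ is a point.

The codimension of $\{\operatorname{ord}h>c\}$ in the arc space of $V$ tends to infinity with $c$. Choose $c$ so that it exceeds $n+\ell\dim V$. Then choose $N>\max(c,\ell)$ as in Proposition 5.5.

Raise all multiplicities of $D$ to $N$. Among the lifts of $\xi$, those with $\operatorname{ord}h>c$ at some point form a closed subset of complex codimension greater than $n$. Apply Lemma 5.2 to this subset, with $-1$ in place of $n$, and then to its complement. This reduces us to a single jet $(x_p)$ modulo $z^N$ with $\operatorname{ord}h(x_p)\le c$.

Now raise the multiplicities to $2N$. By Lemma 5.4(1), the lifts of this jet form an affine space which is fibred, over another affine space, by subspaces of the kind in Proposition 5.5. By Lemma 5.2 again, it suffices to treat one such subspace $\xi$. It is separated from $Z=V\setminus V^\circ$. Propositions 5.3 and 5.5 give
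$$H_i(U_D,A_\xi)\simeq H_i(T_\xi(Z),A_\xi(Z))=0,\qquad i\le n.$$
All the bounds used depend only on $n$ and $\ell$. ∎

## 6. Stabilization for Spaces of Curves

**Theorem 6.1.** *Theorem 1.1 holds under* (∗), *with $\mathcal Z_0$ as in Definition 3.5.*

*Proof.* Take $Z=V\setminus V^s$ and $D=0$, and drop $\xi$ from the notation. By Theorem 5.1 and Proposition 5.3, the map $A(Z)\to T(Z)$ is eventually $(n+1)$-acyclic.

The map $T(Z)\to\operatorname{Map}_\beta(\Sigma,[V^s/G])$ is a homotopy base change of $U\to\operatorname{Map}_\beta(\Sigma,BG)$, so it is highly connected. So is $A(Z)\to\mathcal G\times\mathcal Pic$. Hence the product map
$$\mathcal G\times\mathcal Pic\to\operatorname{Map}_\beta(\Sigma,M)\times\operatorname{Map}_0(\Sigma,B\mathbb C^*)$$
is $(n+1)$-acyclic, where the subscript $0$ denotes the corresponding component. The same then holds for its retract $\mathcal G\to\operatorname{Map}_\beta(\Sigma,M)$. In particular, the smooth variety $\mathcal G$ is connected.

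Put $\mathcal G'=\mathcal G\cap\operatorname{Mor}^{\mathcal Z}_\beta$. By Lemma 4.3, its complement in $\mathcal G$ eventually has arbitrarily large codimension. Every map in $\operatorname{Mor}^{\mathcal Z}_\beta$ is generically in $V^\circ$. So by Lemma 4.1, the complement of $\mathcal G'$ in $\operatorname{Mor}^{\mathcal Z}_\beta$ has dimension at most $\kappa(\beta)-aR+O(1)$.

Near a map $f$, the scheme $\operatorname{Mor}_\beta$ is cut out by $h^1(f^*T_M)$ equations in a smooth variety of dimension $h^0(f^*T_M)$. So every component has at least the expected dimension $\kappa(\beta)+(1-g)\dim M$. For large $R$, it follows that $\mathcal G'$ is dense in $\operatorname{Mor}^{\mathcal Z}_\beta$. This proves 1.

By Theorem 2.2, both inclusions
$$\mathcal G\supset\mathcal G'\subset\operatorname{Mor}^{\mathcal Z}_\beta$$
are eventually $(n+1)$-acyclic. This proves 2.

For based maps, let $D$ be the base point of $\Sigma$, and let $\xi\in V^s$ lie over the base point of $M$. The same argument applies. The expected dimension drops by only $\dim M$, so the discarded loci still have large codimension. Finally, the components of the based continuous mapping space are homotopy equivalent to each other, by the action of $\pi_2(M)$. ∎

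## 7. Removing the Condition (∗), and Examples

We use the following results. For representations $E,X$ with $\langle\underline{\dim}E,\underline{\dim}X\rangle=0$, Schofield's determinant $c(E,X)$ is nonzero exactly when $\operatorname{Hom}(E,X)=\operatorname{Ext}^1(E,X)=0$. We then write $X\in E^\perp$.

- The functions $c(E,\cdot)$ span the semi-invariants on $V$. Those with $\underline{\dim}E=\alpha$ span a weight space of some dimension $\alpha\circ d$. This number is also the dimension of the weight space spanned by the functions $c(\cdot,X)$ [DW, §2].
- If $\alpha\circ d=1$, then $\alpha\circ md=1$ for all $m\ge1$. This is the generalized Fulton conjecture, proved in [DW] following Belkale.
- If $\operatorname{End}E=\mathbb C$ and $\operatorname{Ext}^1(E,E)=0$, then $E^\perp$ is equivalent to the category of representations of an acyclic quiver with one vertex fewer [Sc1].

**Proposition 7.1.** *Every variety $M$ in Theorem 1.1 has a presentation satisfying* (∗).

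*Proof.* Suppose that $V\setminus V^s$ contains an irreducible hypersurface $\{\phi=0\}$. Dividing by $\phi$ turns any semi-invariant of the same weight into a regular function on $M$. So this weight space is a line, and $\phi=c(E,\cdot)$ up to a scalar, with $\alpha=\underline{\dim}E\neq0$ and $\alpha\circ d=1$.

We may therefore write $c(E',X)=\psi(E')\phi(X)$ for $E'$ of dimension $\alpha$. Since $\alpha\circ md=1$, the moduli space of representations of dimension $\alpha$ that are semistable for the weight of $\psi$ is a point. Its semistable locus is $\{\psi\ne0\}$.

Let $E_1$ be a stable summand of the unique polystable representation. Then $V^s\subset E_1^\perp$. Moreover $\operatorname{Ext}^1(E_1,E_1)=0$, since deforming $E_1$ would otherwise give further polystable representations.

Let $Q'$ be the quiver of $E_1^\perp$. The equivalence is given by Hom and tensor product with a projective generator of $E_1^\perp$, so it works in families. It is linear on dimension vectors. Thus $d$ comes from an indivisible vector $d'$, and $\theta$ restricts to a weight $\theta'$.

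Stable representations stay stable in the subcategory. So $M$ is an open subvariety of the stable part of the irreducible moduli space for $(Q',d',\theta')$. Since $M$ is complete, it is the whole moduli space. In particular, semistability equals stability for $Q'$. Induction on the number of vertices finishes the proof. ∎

The statement of Theorem 1.1 depends only on the variety $M$. It therefore follows from Theorem 6.1 and Proposition 7.1.

**Example 7.2.** Let $m\ge5$ be odd, and let $M=(\mathbb P^1)^m/\!/\mathrm{PGL}_2$ with equal weights. This is the moduli space for the quiver with $m$ sources and one sink, with $d=(2;1,\dots,1)$, and (∗) holds.

A configuration of distinct points has proper nonzero subrepresentations of three kinds:

- an arbitrary line in the sink;
- one source together with its image;
- the sink together with a proper subset of the sources.

The first kind has $\langle e,d-e\rangle=1$, and the others are canonical. All its flags are of generic type, and its graded pieces lie in the open orbits whenever these exist. So $\mathcal Z_0$ consists of subvarieties of the divisors $\{x_i=x_j\}$. Theorem 1.1 therefore applies to the space of all curves that meet the locus of distinct points.

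For $m=5$, these divisors are the ten lines on the quintic del Pezzo surface, and no curve with class in the interior of $C$ lies in one of them. We obtain homological stability for the full mapping space of this surface, the case studied in [DT].

**Example 7.3.** Take the Kronecker quiver with three arrows and $d=(2,3)$. For $e=(1,2)$ we have $\langle e,d-e\rangle=0$. The subrepresentations of dimension $e$ of a general representation correspond to the roots of a binary cubic. So $\mathcal Z_0$ contains a triple cover.

Choose a general $x_0\in V_0$ for the chain $0<e<d$, and a line bundle $\mathcal L$ of large degree $t$. Put
$$\mathcal E_i=\mathcal L^{\oplus e_i}\oplus\mathcal O^{\oplus(d_i-e_i)},\qquad s=x_0+s_+,$$
with $s_+\in H^0(\mathcal L)\otimes V_+$ general. The map $\pi_e$ is étale along $x_0+V_+$, and the unstable points of this space form a cone of codimension at least two. So $s$ defines a map $\Sigma\to M$ of class $te$, and all its small deformations lift to the triple cover.

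The vector $e$ generates $H_2(M,\mathbb Z)$. Thus the full scheme $\operatorname{Mor}_\beta(\Sigma,M)$ is reducible for every large $\beta$. Its extra components cannot be removed by discarding only the curves contained in a proper closed subset of $M$.

## References

[AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. Roy. Soc. London A 308 (1983).

[Au] A. Aumonier, *An h-principle for complements of discriminants*, arXiv:2112.00326.

[BFG] C. Bernert, L. Faisant, J. Glas, *Motivic counting of curves on split quintic del Pezzo surfaces*, arXiv:2603.27668.

[BHM] C. Boyer, J. Hurtubise, R. Milgram, *Stability theorems for spaces of rational curves*, Internat. J. Math. 12 (2001).

[BHMM] C. Boyer, J. Hurtubise, B. Mann, R. Milgram, *The topology of the space of rational maps into generalized flag manifolds*, Acta Math. 173 (1994).

[BS] T. Browning, W. Sawin, *A geometric version of the circle method*, Ann. of Math. 191 (2020).

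[CJS] R. Cohen, J. Jones, G. Segal, *Stability for holomorphic spheres and Morse theory*, Contemp. Math. 258 (2000).

[DLTT] R. Das, B. Lehmann, S. Tanimoto, P. Tosteson, *Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces*, arXiv:2506.17071.

[DT] R. Das, P. Tosteson, *Homology of spaces of curves on blowups*, arXiv:2405.12968.

[DW] H. Derksen, J. Weyman, *The combinatorics of quiver representations*, Ann. Inst. Fourier 61 (2011).

[Fe] J. Fei, *Tropical F-polynomials and general presentations*, arXiv:1911.10513.

[Gu] M. Guest, *The topology of the space of rational curves on a toric variety*, Acta Math. 174 (1995).

[HL] H. Hamm, Lê D. T., *Rectified homotopical depth and Grothendieck conjectures*, The Grothendieck Festschrift II (1990).

[Ki] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[Kw] F. Kirwan, *On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles*, Ark. Mat. 24 (1986).

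[LT] B. Lehmann, S. Tanimoto, *Geometric Manin's conjecture and rational curves*, Compos. Math. 155 (2019).

[Mo] J. Mostovoy, *Spaces of rational maps and the Stone–Weierstrass theorem*, Topology 45 (2006).

[PS] B. Poonen, K. Slavov, *The exceptional locus in the Bertini irreducibility theorem for a morphism*, Int. Math. Res. Not. (2022).

[Re] N. Ressayre, *Geometric invariant theory and the generalized eigenvalue problem*, Invent. Math. 180 (2010).

[Sc1] A. Schofield, *Semi-invariants of quivers*, J. London Math. Soc. 43 (1991).

[Sc2] A. Schofield, *General representations of quivers*, Proc. London Math. Soc. 65 (1992).

[Se] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).

[Ta] S. Tanimoto, *Homological sieve and Manin's conjecture*, arXiv:2605.09896.

[Va] V. Vassiliev, *Complements of discriminants of smooth maps: topology and applications*, Amer. Math. Soc., 1992.

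[Zv] V. Zveryk, *Stabilization of Kac polynomials along root strings*, arXiv preprint, 2025.
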